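\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cy}[theo]{Corollary}
\newtheorem{df}[theo]{Definition}
\newtheorem{conj}[theo]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\title[Zariski dense orbits on threefolds]{Rational maps over $p$-adics and Zariski dense orbits of non-invertible maps of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Zariski dense orbit conjecture for all dominant rational self-maps of degree at least two of varieties of dimension at most three, over any algebraically closed field of characteristic zero. The proof develops the method of Borisov and Sapir of lifting periodic points from finite fields to $p$-adics. Its main step is a stability theorem for invariant curves.
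\end{abstract}

\maketitle

\section{Introduction}

Borisov and Sapir showed in \cite{BS1} that a dominant polynomial self-map of a variety over a finite field has periodic points outside any given proper closed subset. In \cite{BS2} they lifted such points to $p$-adically recurrent points, in order to construct finite quotients of mapping tori. Here we use the same idea to construct large orbits.

Let $X$ be an irreducible variety over an algebraically closed field $k$ of characteristic zero, and let $f\colon X\dashrightarrow X$ be a dominant rational map. If $\phi\circ f=\phi$ for a non-constant rational function $\phi$, then no orbit is Zariski dense. The following conjecture, which extends one of S.-W. Zhang \cite{Zh}, says that there is no other obstruction.

\begin{conj}[\cite{MS,ABR}]\label{zdo}
If every $f$-invariant rational function is constant, then some point of $X(k)$ has a well-defined and Zariski dense orbit.
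\end{conj}

For uncountable $k$ this is a theorem of Amerik and Campana \cite{AC}. The difficult case is $k=\Q^{\alg}$, where countably many invariant subvarieties might cover $X(k)$. Amerik \cite{Am} combined periodic points over finite fields with $p$-adic interpolation to find infinite orbits. Xie proved the conjecture for polynomial maps of the plane \cite{X0} and for endomorphisms of smooth projective surfaces \cite{X1}. The closest earlier work in dimension three concerns birational maps over $\Q^{\alg}$. After Matsuzawa and Wang \cite{MW}, Matsuzawa and Xie \cite{MX} proved the conjecture for those whose first dynamical degree $\lambda_1$ exceeds $1$.

These last results compare the growth of heights along an orbit with the dynamical degrees $\lambda_i$. Can such a comparison settle the non-invertible case too? It cannot. The maps $(t^2,s_1,s_2)$ and $(t^2,2s_1,3s_2)$ of $\A^3$ both have $\lambda_1=\lambda_2=\lambda_3=2$. The second has dense orbits, while every orbit of the first lies on a line. So when the three degrees coincide, one has to show that sufficiently many invariant curves produce an invariant function, with no a priori bound on the degrees of the curves. We do this, and obtain the following.

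\begin{theo}\label{main}
Conjecture \ref{zdo} holds whenever $\dim X\le 3$ and $f$ is not birational.
\end{theo}

We do not treat birational maps. Adding the result of \cite{MX} gives the first part of the next statement. The second part holds because an orbit is defined over a single number field.

\begin{cy}
Over $\Q^{\alg}$, Conjecture \ref{zdo} holds for every dominant rational self-map of a threefold with $\lambda_1>1$. A threefold over a number field has potentially dense rational points if it has a dominant rational self-map of degree at least two without non-constant invariant functions.
\end{cy}

An example shows how curves are excluded. Let
$$f(t,s_1,s_2)=(t^2+s_1,\ 2s_2,\ s_1+ts_2).$$
This map has degree $2$. The line $C=\{s_1=s_2=0\}$ is its own preimage, and $f$ acts on it by squaring. Modulo $3$ the point $\bar x=(1,0,0)$ is fixed. Its iterated preimages are the points $(\zeta,0,0)$ with $\zeta$ a root of unity of $2$-power order, and $f$ is \'etale at all of them.

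The $3$-adic lifts of $\bar x$ are recurrent, and under a suitable iterate $h=f^N$ their orbits have irreducible closures. Choose an algebraic lift $y$ whose preimages under $h$ are Galois conjugate. The closure $Z$ of its orbit contains one preimage, hence all of them, and it follows that $Z$ is its own preimage. Suppose that $Z$ is a curve and $s(y)=\e\xi$ with $\e$ small. The curve passes through the infinitely many residue classes lying over $\bar x$, and it looks the same in all of them. This forces the piece of $Z$ around $y$ to be a disc. On that disc $h$ has a fixed point $P$, with $s(P)/\e$ congruent to $\xi$.

If this happened for all small $\e$ and all directions $\xi$, the fixed points of $h$ would fill a surface meeting $C$. That is impossible: at the meeting point the derivative of $h$ has eigenvalue $2^N$ along $C$ and determinant $(-2)^N$ across $C$. So some $Z$ has dimension at least two.

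The general proof needs three additions.
\begin{itemize}
\item The curve $C$ is not given. It is the closure of a first orbit, found by the same combination of recurrence and Hilbert's irreducibility theorem (Section \ref{padic}).
\item A surface of fixed points may exist. In that case we use it to bound the number of sheets of nearby invariant curves over $C$, and then their degrees (Section \ref{curves}). This is a $p$-adic analogue of Reeb's stability theorem for foliations.
\item The degree bound needs a sharp estimate for the degrees of the iterates. We get it from results of Xie \cite{X2} and of Dang and Favre \cite{DF} (Section \ref{dense}).
\end{itemize}

\section{Rational maps over $p$-adics}\label{padic}

In this section and the next, $K$ is a finitely generated field of characteristic zero, which we replace by finite extensions when convenient. The variety $X$ is smooth, projective and geometrically irreducible over $K$, of dimension $d\ge1$, with a very ample divisor $H$ and a dominant rational self-map $f$. Subvarieties are geometrically irreducible, and may be defined over extensions of $K$.

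For an odd prime $p$, let $\OO$ be the ring of Witt vectors of $\F_p^{\alg}$ and let $E$ be its fraction field. We write $\OO\la T\ra$ and $E\la T\ra$ for power series whose coefficients tend to zero. A bar denotes reduction to the residue field.

\begin{df} Let $g$ be an iterate of $f$, and $\deg g=[K(X):g^*K(X)]$.
\begin{itemize}
\item The map $g$ is {\em finite \'etale over} an open set $W$ if it restricts to a finite \'etale morphism $W'\to W$ for some open $W'\subset X$. This holds for all small enough $W$. By properness, $W'$ contains every point at which $g$ is defined with value in $W$.
\item A subvariety $Z$ is {\em totally invariant} under $g$ if $g^{-1}(Z\cap W)=Z\cap W'$ for some such $W$ meeting $Z$. Then $g|_Z$ has degree $\deg g$. Comparing degrees, we get the same equality for every such $W$ meeting $Z$. Also, $Z$ is totally invariant under the iterates of $g$.
\item Fix an embedding $K\subset E$ and an affine open $V\subset X$. A {\em $g$-disc} is a non-empty open set $U\subset V(E)$ with the following properties. The map $g$ is defined and \'etale at the points of $U$, and $g(U)\subset U$. For each $y\in U$ there is a homomorphism of $E$-algebras $E[V]\to E\la z\ra$ whose value at $z=n$ is evaluation at $g^n(y)$, for all $n\ge0$.
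\end{itemize}
\end{df}

The first lemma is the source of periodic points. For polynomial maps it is in \cite{BS1}. The version for rational maps is due to Hrushovski \cite{Hr}; see \cite{Va} for a geometric proof.

\begin{lemma}\label{frob}
Let $\phi$ be a dominant rational self-map of a geometrically irreducible variety over $\F_q$, defined on a non-empty open set $V$. Then $\phi(x)=\mathrm{Fr}_q^n(x)$ for some $x\in V(\F_q^{\alg})$ and some $n\ge1$. In particular $x$ is periodic and its orbit lies in $V$.
\end{lemma}

Recurrence of the lifts will be used in the following analytic form, due to Poonen \cite{Po} after Bell, Ghioca and Tucker \cite{BGT}.

\begin{lemma}\label{flow}
If $G\in\OO\la T_1,\dots,T_d\ra^d$ and $G(T)\equiv T \bmod p$, then there is $\Phi\in\OO\la z,T\ra^d$ with $\Phi(n,T)=G^n(T)$ for all $n\ge0$ and $\Phi(z,T)\equiv T\bmod p$.
\end{lemma}

The last congruence can be read from Poonen's formula $\Phi=\sum_j\binom zj\Delta^jT$, where $\Delta\psi=\psi\circ G-\psi$. Indeed $p^j$ divides $\Delta^jT$, and $p^j/j!\in p\OO$ for $j\ge1$.

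Finitely many varieties and morphisms over $K$ extend over a finitely generated subring $A$ of $K$, smooth over $\Z[1/2]$. After localizing $A$, the extension preserves smoothness, finiteness, \'etaleness and geometric integrality of the fibers. A homomorphism $A\to\F_p^{\alg}$ lifts to an embedding $A\to\OO$: send \'etale coordinates to algebraically independent lifts and apply Hensel's lemma. We call the result of this base change a {\em model over $\OO$}. Its special fiber is defined over a finite field. The next lemma is essentially in \cite{Am}.

\begin{lemma}\label{disc}
Let $V$ be a non-empty affine open set on which $f$ is defined and \'etale. There are an embedding $K\subset E$, an iterate $g$ and a $g$-disc $U$ such that the $f$-orbits of the points of $U$ lie in $V$.
\end{lemma}

\begin{proof}
Take a model $\mathcal V$ of $V$ on which $f$ is \'etale. Lemma \ref{frob} gives a point $\bar x$ of some period $n$ whose orbit lies in $\bar V$. The map $f^n$ acts on the completed local ring $\OO[[x_1,\dots,x_d]]$ at $\bar x$. In the coordinates $T=x/p$ it is given by elements of $\OO\la T\ra$, and reduces to an invertible affine map over $\F_p^{\alg}$. That map has finite order, so Lemma \ref{flow} applies to an iterate $g$ of $f^n$. Let $U$ be the set of points of $\mathcal V(\OO)$ reducing to $\bar x$. Regular functions on $V$ belong to $E\la T\ra$, and we substitute $\Phi(z,T(y))$ for $T$.
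\end{proof}

\begin{lemma}\label{hilb}
Let $Y$ be a geometrically integral variety over $K$ and $Y\to\A^d$ a dominant generically finite morphism. The points of $\Z^d$ whose fiber is the spectrum of a field are Zariski dense.
\end{lemma}

\begin{proof}
Over an open subset of $\A^d$, the variety $Y$ is given by an absolutely irreducible polynomial $P(T,u)$, monic in $u$. Its coefficients lie in a normal finitely generated $\Q$-algebra $A$ with fraction field $K$. By the Bertini--Noether theorem, some specialization $P_0$ of $P$ to a number field $K_0=A/\mathfrak m$ is absolutely irreducible. By Hilbert's theorem \cite[Ch.~9]{La}, $P_0(n,u)$ is irreducible over $K_0$ for a Zariski dense set of $n\in\Z^d$. For these $n$ the polynomial $P(n,u)$ is irreducible over $K$, since its monic factors have coefficients in $A$.
\end{proof}

Hilbert's theorem is used in \cite{X1,MX} to find algebraic points satisfying local conditions. We apply it to the map itself, much as in N\'eron's specialization theorem for abelian varieties.

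\begin{theo}\label{total}
Let $U$ be a $g$-disc. The points $y\in U$ which are algebraic over $K$, and whose $g$-orbit has as its Zariski closure a totally invariant subvariety, are dense in $U$.
\end{theo}

\begin{proof}
Choose an affine open $W\subset V$ over which $g$ is finite \'etale and which has an \'etale map $\pi\colon W\to\A^d$. Let $U'$ be a non-empty open subset of $U$. The set $\pi(U'\cap W(E))$ is open and non-empty. Algebraic numbers are dense in $E$, so after enlarging $K$ this set contains $a+p^j\Z^d$ for some $a\in K^d$ and some $j$. Apply Lemma \ref{hilb} to $p^{-j}(\pi\circ g-a)\colon W'\to\A^d$. We obtain $y\in U'\cap W(E)$, with $L=K(y)$ finite over $K$, such that $g^{-1}(y)$ is a single closed point of $X_L$.

Let $Z$ be the closure of the orbit of $y$. It is defined over $L$. Its ideal in $E[V]$ is the kernel of the homomorphism to $E\la z\ra$, because a non-zero element of $E\la z\ra$ has finitely many zeros in $\Z$. So $Z$ is irreducible, and it is geometrically irreducible since its rational points are dense. For the same reason the points $g^n(y)$, $n\ge1$, are dense in $Z$. Thus $g$ maps $Z$ dominantly to itself.

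The point $y$ is smooth on $Z$. Indeed, some $g^n(y)$ is smooth on $Z$, and the derivative of $g^n$ embeds $T_yZ$ in $T_{g^n(y)}Z$.

The scheme $Z'=g^{-1}(Z\cap W)$ is finite \'etale over $Z\cap W$. Each of its irreducible components meets $g^{-1}(y)$. No two components meet there, since $Z'$ is smooth over $y$. One component is $Z\cap W'$. It is defined over $L$, so it contains all of $g^{-1}(y)$. Hence it is the only component.
\end{proof}

\section{Invariant curves over $p$-adics}\label{curves}

Let $d\ge2$ and let $g$ be an iterate of $f$ with $\deg g\ge2$. Fix a curve $C$ over $K$ which is totally invariant under $g$, and an open set $V$ meeting $C$. On $C$ we can find a periodic point for which the whole backward orbit avoids the bad locus.

\begin{lemma}\label{model}
There are a model $(\cX,\cH,\cC)$ of $(X,H,C)$ over $\OO$, an affine open $\cW\subset\cX$, an iterate $h$ of $g$ and a point $\bar x\in\bar C\cap\cW$ with the following properties.
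\begin{enumerate}
\item There are \'etale coordinates $t$, $s=(s_1,\dots,s_{d-1})$ on $\cW$, vanishing at $\bar x$, such that $\cC\cap\cW$ is defined by $s=0$.
\item The map $h$ restricts to a finite \'etale morphism $\cW_1\to\cW_2$ of open subsets of $\cW$, and $h^{-1}(\cC\cap\cW_2)=\cC\cap\cW_1$.
\item We have $h(\bar x)=\bar x$, and all iterated preimages of $\bar x$ lie in $\cW_1\cap\cW_2$. The $g$-orbit of any point of $X(E^{\alg})$ reducing to $\bar x$ lies in $V$.
\item For every $\e=p^l$ with $l\ge2$, the map $h$ is congruent to the identity modulo $p$ in the coordinates $T=t/p$, $S=s/\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose an affine open $W\subset V$ meeting $C$, over which $g$ is finite \'etale, with \'etale coordinates $(t,s)$ such that $C\cap W=\{s=0\}$. Take a model of these data and of $g\colon W'\to W$.

The map $g$ induces a self-map of the normalization of $\bar C$. On this normalization, the complement of $\bar C\cap\cW\cap\cW'$ is finite. Its forward orbit is also finite, because everything is defined over a finite field. Lemma \ref{frob} gives a periodic point $\bar x$ outside this forward orbit. All iterated $g$-preimages of $\bar x$ then lie in $\cW\cap\cW'$. Subtract a constant from $t$ so that it vanishes at $\bar x$.

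Let $n$ be the period of $\bar x$. The map $g^n$ acts on $\OO[[t,s]]$ and preserves the ideal $(s)$. In the coordinates $(T,S)$ it therefore reduces to an invertible affine map $(T,S)\mapsto(a_0+a_1T,MS)$, which does not depend on $l\ge2$. So some power $h=g^j$ of $g^n$ satisfies (4).

Let $\cW_2$ be the set of points of $\cW$ whose successive $g$-preimages, up to order $j$, all lie in $\cW$. It is open because finite maps are closed. With $\cW_1=h^{-1}(\cW_2)$ we have (2) and (3).
\end{proof}

Put $\delta=\deg h$ and $B=\bigcup_j h^{-j}(\bar x)$. The set $B\subset\bar C$ is infinite, since $h^{-j}(\bar x)$ has $\delta^j$ elements. For $\e=p^l$, $l\ge2$, let $U_\e$ be the set of points of $\cW(\OO)$ which reduce to $\bar x$ and satisfy $s\equiv0\bmod\e$. By (4) and Lemma \ref{flow}, it is an $h$-disc.

For these $\e$, and also for $\e=1$, put $\cW^\e=\mathrm{Spec}\,\OO[\cW][s/\e]$. This is the chart of the blow-up of the ideal $(\e,s)$ on which $\e$ generates that ideal. Blowing up commutes with flat base change. So by (2), the base change of $h\colon\cW_1\to\cW_2$ to $\cW^\e$ is a finite \'etale map between the open subsets of $\cW^\e$ lying over $\cW_1$ and $\cW_2$.

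Call a curve $C'$ over $E$ {\em nearby} if it is totally invariant under $h$ and contains a point reducing to $\bar x$. Given such a curve, let $\cY^\e$ be the normalization of its closure in $\cW^\e$, taken after a finite extension $\OO'$ of $\OO$. By the reduced fiber theorem \cite{BLR}, we can choose $\OO'$ so that the special fiber $\bar\cY^\e$ is reduced. Let $\cY_i^\e$ be the part of $\cY^\e$ over $\cW_i$. Normalization commutes with \'etale base change, so total invariance gives
\begin{equation}\label{cart}
\cY^\e_1=\cW_1\times_{h,\cW_2}\cY_2^\e .
\end{equation}
In particular $h$ lifts to a finite \'etale map $\cY_1^\e\to\cY_2^\e$. We say that a component of $\bar\cY^\e$ is {\em principal} if its image in $\cW$ is a dense subset of $\bar C$.

\begin{lemma}\label{smooth}
A nearby curve $C'$ is smooth at every point reducing to $\bar x$. Every point $\bar y$ of $\bar\cY^\e$ over $\bar x$ is smooth and lies on a principal component.
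\end{lemma}

\begin{proof}
The iterated preimages of a singular point reducing to $\bar x$ would be infinitely many singular points of $C'$. This proves the first claim.

Only finitely many points of $\bar C$ lie under a singular point of $\bar\cY^\e$ or under a non-principal component. Choose $b\in B$ outside this finite set, with $h^j(b)=\bar x$. By \eqref{cart}, some point $\bar y'$ over $b$ is mapped to $\bar y$ by $h^j$, which is \'etale at $\bar y'$. So $\bar y$ is smooth. Its component is the image of the principal component through $\bar y'$, and hence is principal.
\end{proof}

\begin{lemma}\label{fixed}
Suppose that the closure of the $h$-orbit of $y\in U_\e$ is a totally invariant curve $C'$. Then $h$ has a fixed point $P\in C'(E^{\alg})$ which reduces to $\bar x$ and satisfies $|s(P)-s(y)|<|\e|$.
\end{lemma}

\begin{proof}
Lemma \ref{flow}, applied in the coordinates $(T,S)$, gives a morphism
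$$\mathrm{Spec}\,\OO'\la z\ra\longrightarrow\cW^\e$$
which sends $z=n$ to $h^n(y)$ and dominates the closure of $C'$. Its reduction is constant, with value the reduction of $y$ in $\cW^\e$. The ring $\OO'\la z\ra$ is a normal domain, so the morphism lifts uniquely to $\cY^\e$. The reduction of the lift maps an affine line into a finite fiber. It is therefore constant, with some value $\bar y$. The lift turns $z\mapsto z+1$ into $h$, so $h(\bar y)=\bar y$.

By Lemma \ref{smooth}, the completed local ring of $\cY^\e$ at $\bar y$ is $\OO'[[u]]$. Write $h^*u=\eta(u)$, so that $\bar\eta(0)=0$. If $\bar\eta(u)=u$, then $h$ is the identity on a principal component, and hence on $\bar C$. This is impossible as $\delta>1$. So $\eta(u)-u$ has finite positive Weierstrass degree, and has a root with $|u|<1$. This root is a fixed point $P$ with the same reduction as $y$ in $\cW^\e$.
\end{proof}

From now on we make the following assumption, which will be verified in Section \ref{dense}.
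\begin{itemize}
\item[$(*)$] For every $\e=p^l$, $l\ge2$, the points whose $h$-orbit has as its closure a totally invariant curve are dense in $U_\e$.
\end{itemize}
Let $J\subset\OO[[t,s]]$ be the ideal generated by $h^*t-t$ and the $h^*s_i-s_i$. It defines the fixed points of $h$ which reduce to $\bar x$.

\begin{lemma}\label{theta}
There is a non-unit $\Theta\in\OO[[t,s]]$ which divides every element of $J$ and satisfies $\bar\Theta(t,0)\ne0$.
\end{lemma}

\begin{proof}
Since $h$ is not the identity on $\bar C$, the series $h^*t-t$ is non-zero modulo $(p,s)$. By Weierstrass preparation, $\Lambda=\OO[[t,s]]/J$ is finite over $\OO[[s]]$.

Suppose that $J$ contains a non-zero $\Psi\in\OO[[s]]$. Write the lowest homogeneous part of $\Psi$ as $c\Psi_0$, where $c\in\OO$ and $\bar\Psi_0\neq0$, and let $j$ be its degree. Choose $\xi\in\OO^{d-1}$ with $\bar\Psi_0(\bar\xi)\ne0$, and choose $\e$ with $|\e|<|c|$. Then $|\Psi(s)|=|c\e^j|\ne0$ whenever $|s-\e\xi|<|\e|$. By $(*)$, Lemma \ref{fixed} applies to some $y\in U_\e$ with $|s(y)-\e\xi|<|\e|$. It gives a fixed point $P$ with $\Psi(s(P))\neq0$, a contradiction.

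So $\OO[[s]]$ embeds in $\Lambda$, and $\dim\Lambda=d$. Hence $J$ lies in a height one prime $(\Theta)$ of the factorial ring $\OO[[t,s]]$. Since $\Theta$ divides $h^*t-t$, we have $\bar\Theta(t,0)\ne0$.
\end{proof}

Thus the fixed points of $h$ contain a hypersurface crossing $C$. Every sheet of a nearby curve has to meet this hypersurface, whereas the curve has few fixed points. For a nearby curve $C'$, let $Y$ be its normalization and $\gamma\colon Y\to Y$ the map of degree $\delta$ induced by $h$.

\begin{lemma}\label{sheets}
For a nearby curve, every principal component $\Gamma$ of $\bar\cY^1$ has degree $m\le4\delta$ over $\bar C$.
\end{lemma}

\begin{proof}
Since $\delta>1$, the curve $Y$ has genus $0$ or $1$. So $\gamma$ has at most $(1+\sqrt\delta)^2\le4\delta$ fixed points, counted with multiplicity.

The curve $\Gamma$ is finite over $\bar C\cap\cW$. Let $\bar y_i$ be its points over $\bar x$, with ramification indices $e_i$, so that $\sum e_i=m$. By Lemma \ref{smooth}, the completed local ring of $\cY^1$ at $\bar y_i$ is $\OO'[[u]]$. The image of $\Theta$ in this ring reduces to $\bar\Theta(\bar t(u),0)$, whose order is finite and at least $e_i$. Hence $\Theta$ has at least $m$ zeros in the union of these disjoint discs of $Y$, counted with multiplicity.

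Each zero maps to a fixed point of $h$ at which $C'$ is smooth, by Lemma \ref{smooth}. So it is a fixed point of $\gamma$. Near it, $J$ generates the ideal of the fixed point scheme of $\gamma$. Since $\Theta$ divides all elements of $J$, the order of the zero is at most the multiplicity of the fixed point. Therefore $m\le4\delta$.
\end{proof}

The reduction of $C'$ in $\cX$ may have components other than $\bar C$, so this does not yet bound the degree of $C'$. Let $\cH_k$ be the pullback of $\cH$ by $h^k$, extended from the domain of $h^k$ to a line bundle on the regular scheme $\cX$. Its generic fiber $H_k$ is effective, and we put $\deg_1(h^k)=H_k\cdot H^{d-1}$. Effective divisor classes of bounded degree form a bounded set in $N^1(X)_{\mathbb R}$. Hence there is a constant $c$, depending only on $(X,H,C)$, with
\begin{equation}\label{bez}
\delta^k(H\cdot C)\le H_k\cdot C\le c\deg_1(h^k).
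\end{equation}
The first inequality holds because the sections defining $h^k$ do not all vanish on $C$.

\begin{lemma}\label{degree}
Every nearby curve $C'$ satisfies
$$H\cdot C'\le 4\delta c\,\limsup_{k\to\infty}\delta^{-k}\deg_1(h^k).$$
\end{lemma}

\begin{proof}
Put $D=H\cdot C'$. Normalize the closure of $C'$ in $\cX_{\OO'}$ and resolve its singularities. We obtain a regular projective model $\cY$ of $Y$ with a morphism $\iota\colon\cY\to\cX$. We use intersection theory on arithmetic surfaces as in \cite[Ch.~9]{Liu}.

By Lemma \ref{smooth}, there is a principal component $\Gamma$. We regard it as a component of multiplicity one of the special fiber $\mathcal F$ of $\cY$. By \eqref{cart}, all preimages of a principal component are principal. So $h$ maps the finite set of principal components onto itself, and therefore permutes it. Consider only those $k$ for which the $k$-th power of this permutation is trivial. Then the valuation defined by $\Gamma$ is its own only preimage under $\gamma^k$.

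The intersection form is negative definite on the components of $\mathcal F$ other than $\Gamma$. So we can write $\iota^*\cH=\mathcal M+\Xi$, where $\Xi$ is a vertical $\Q$-divisor and $\mathcal M$ has degree zero on all these components. Choose $a$ with $-a\mathcal F\le\Xi\le a\mathcal F$.

Let $\pi\colon\cY_k\to\cY$ be a regular model on which $\gamma^k$ extends to a morphism $\gamma_k\colon\cY_k\to\cY$. Let $\Gamma_k$ be the strict transform of $\Gamma$. It is the only component which $\gamma_k$ maps onto $\Gamma$. By the projection formula, $\gamma_k^*\mathcal M$ has degree zero on all other components. Its generic fiber has degree $\delta^kD$, and $\Gamma_k$ has multiplicity one. Therefore
$$\gamma_k^*\mathcal M\cdot\pi^*\Gamma=\gamma_k^*\mathcal M\cdot\Gamma_k=\delta^kD .$$
The divisor $\pi_*\gamma_k^*\Xi$ lies between $-a\mathcal F$ and $a\mathcal F$ on the fixed model $\cY$. So $\gamma_k^*\Xi\cdot\pi^*\Gamma$ is bounded independently of $k$.

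Now pull back to $\cY_k$ the sections of $\cH_k$ which define $h^k$. They define the morphism $\iota\circ\gamma_k$, so
$$\pi^*\iota^*\cH_k=\gamma_k^*\iota^*\cH+\mathcal E,$$
where $\mathcal E$ is their divisor of common zeros. It does not contain $\Gamma_k$, because $h^k$ is defined at the generic point of $\bar C$. Thus $\mathcal E\cdot\pi^*\Gamma=\pi_*\mathcal E\cdot\Gamma\ge0$. Intersecting the last display with $\pi^*\Gamma$ gives
$$m\,(H_k\cdot C)=m\,(\cH_k\cdot\bar C)=\iota^*\cH_k\cdot\Gamma\ge\delta^kD-O(1).$$
Divide by $\delta^k$, let $k\to\infty$, and apply Lemma \ref{sheets} and \eqref{bez}.
\end{proof}

We can now state the result of this section.

\begin{theo}\label{stab}
Let $h$ and $U_\e$ be constructed as above, and assume $(*)$.
\begin{enumerate}
\item There is a curve over $E^{\alg}$ which is fixed pointwise by $h$ and contains a point whose $g$-orbit lies in $V$.
\item If $\deg_1(h^k)=O(\delta^k)$, then $f$ has a non-constant invariant rational function.
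\end{enumerate}
\end{theo}

\begin{proof}
The series $\Theta(t,0)$ has a zero with $|t|<1$. By Lemma \ref{theta}, the fixed locus of $h$ has dimension $d-1\ge1$ at the corresponding point. Take a curve in the fixed locus through this point. With Lemma \ref{model}(3), this proves (1).

In case (2), Lemma \ref{degree} and $(*)$ give a Zariski dense set of points whose $h$-orbits lie on curves of degree at most some $D$. Choose $n$ with $r=h^0(X,nH)>nD+1$. On each of these curves some non-zero section of $nH$ vanishes. Divide a basis of $H^0(X,nH)$ by a fixed section, to get $K$-linearly independent functions $\phi_1,\dots,\phi_r$. The determinant $\det(\phi_i\circ h^j)_{1\le i\le r,\,0\le j<r}$ vanishes on a Zariski dense set, so it is zero.

We conclude by Casorati's argument. One of the vectors $v_j=(\phi_i\circ h^j)_i$ with $j<r$ is a $K(X)$-linear combination of the preceding ones. Applying $h^*$ repeatedly, we see that all the $v_j$ span a proper subspace $M\subset K(X)^r$. Since $h^*$ preserves $M$ and sends a reduced echelon basis to a reduced echelon basis, the entries of that basis are $h$-invariant. They are not all in $K$, for otherwise the $\phi_i$ would satisfy a linear relation over $K$. So $h=f^N$ has a non-constant invariant function $\phi$. One of the elementary symmetric functions of $\phi,\phi\circ f,\dots,\phi\circ f^{N-1}$ is non-constant, and all of them are $f$-invariant.
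\end{proof}

\section{Zariski dense orbits}\label{dense}

This section proves Theorem \ref{main} in the following more precise form.

\begin{theo}\label{precise}
Let $X$ be an irreducible variety of dimension $d\le3$ over an algebraically closed field $k$ of characteristic zero. Let $f$ be a dominant rational self-map of $X$ with $\deg f\ge2$ and with no non-constant invariant rational function. Then every non-empty open subset of $X$ contains the whole orbit of some point of $X(k)$ whose orbit is Zariski dense.
\end{theo}

The statement is birationally invariant. So we may assume that $X$ is smooth and projective, and that all data are defined over a finitely generated field $K\subset k$. As at the end of the last proof, no iterate of $f$ has a non-constant invariant function.

We need two known facts, and include their proofs. The first goes back to Cantat and to Bell, Rogalski and Sierra; see \cite{BMT}.

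\begin{lemma}\label{hyper}
For each iterate $g$ of $f$, only finitely many hypersurfaces over $K^{\alg}$ are totally invariant under $g$.
\end{lemma}

\begin{proof}
Suppose not, and fix a finite \'etale restriction $g\colon W'\to W$. Taking sums of Galois conjugates, we get infinitely many prime divisors $D_i$ over $K$ with $g^*(D_i|_W)=D_i|_{W'}$. The groups $\mathrm{Pic}(X_K)$ and $\Gamma(W',\OO_X)^*/K^*$ are finitely generated \cite{Ka,La}. By the first fact, the functions $\phi$ whose divisors are supported on the $D_i$ form a group of infinite rank modulo constants. For each of them, $g^*\phi/\phi$ is a unit on $W'$. By the second fact, there are $\phi_0,\dots,\phi_d$, multiplicatively independent modulo constants, with $g^*\phi_i\in K^*\phi_i$.

These functions are algebraically dependent. Monomials in them are eigenvectors of $g^*$, and eigenvectors with distinct eigenvalues are linearly independent. So two different monomials have the same eigenvalue. Their ratio is a non-constant invariant function, a contradiction.
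\end{proof}

Let $H^{(n)}$ be the pullback of $H$ by $f^n$ to a birational model on which $f^n$ is a morphism. Put
$$\deg_i(f^n)=(H^{(n)})^i\cdot H^{d-i},\qquad \lambda_i=\lim_{n\to\infty}\deg_i(f^n)^{1/n},\qquad \mu_i=\lambda_i/\lambda_{i-1}.$$
The limits exist, $\lambda_0=1$, $\lambda_d=\deg f$, and $\mu_1\ge\dots\ge\mu_d$; see \cite{Da}. The second fact is a consequence of Xie's recursive inequalities \cite{X2}.

\begin{lemma}\label{gap}
Let $1\le r<d$ and $\mu_{r+1}<\rho<\mu_r$. There is a non-empty open set $V$ with the following property. If a curve $\Gamma$, over any extension of $K$, contains a point whose $f$-orbit lies in $V$, then no iterate $f^n$ maps $\Gamma$ to itself with degree $\rho^n$.
\end{lemma}

\begin{proof}
Choose rational numbers with $\mu_{r+1}<\beta<\rho<\alpha<\mu_r$. We claim that for large $m$ the divisor
$$R=H^{(2m)}-(\alpha^m+\beta^m)H^{(m)}+(\alpha\beta)^mH$$
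is big. Put $A=H^{(2m)}+(\alpha\beta)^mH$. By Siu's criterion it suffices to prove that $A^d>2d\alpha^m(A^{d-1}\cdot H^{(m)})$. We have $A^d\ge(\alpha\beta)^{m(d-r)}\deg_r(f^{2m})$.

Dang's form of Siu's inequality \cite{Da} says that for $M$ nef, $N$ big and nef, and $\Pi$ a product of $d-j$ nef divisors,
$$(M^j\cdot\Pi)(N^d)\le c_d\,(M^j\cdot N^{d-j})(N^j\cdot\Pi).$$
With $M=H^{(2m)}$ and $N=H^{(m)}$ this gives
$$(H^{(2m)})^j\cdot H^{(m)}\cdot H^{d-1-j}=O\big(\deg_j(f^m)\deg_{j+1}(f^m)\big).$$
So it is enough to check that
$$\alpha\lambda_j\lambda_{j+1}(\alpha\beta)^{r-1-j}<\lambda_r^2\qquad(0\le j<d).$$
Passing from $j-1$ to $j$ multiplies the left side by $\mu_j\mu_{j+1}/\alpha\beta$. Hence it is largest at $j=r-1$ or $j=r$. There the inequality reads $\alpha<\mu_r$ and $\mu_{r+1}<\beta$ respectively. This proves the claim.

Write $R$ as the sum of an ample and an effective $\Q$-divisor. Choose $V$ in the domain of $f$, in the locus where the birational model is isomorphic to $X$, and away from the effective part.

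Suppose that $f^n$ maps a curve $\Gamma$ as in the statement to itself with degree $\rho^n$. Let $a_j>0$ be the degree of the pullback of $H$ by $f^j$ to the normalization of $\Gamma$. Then $\rho^{-j}a_j$ is periodic in $j$. Every curve $f^j(\Gamma)$ meets $V$, so
$$a_{j+2m}-(\alpha^m+\beta^m)a_{j+m}+(\alpha\beta)^ma_j\ge0 .$$
Multiply by $\rho^{-j}$ and sum over a period. We get $(\rho^m-\alpha^m)(\rho^m-\beta^m)\ge0$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Inside the given open set choose an affine open $V_0$ on which $f$ is defined and \'etale. If $d=3$, shrink $V_0$ so that Lemma \ref{gap} holds on it for $(r,\rho)=(1,\lambda_3)$ if $\mu_2<\lambda_3<\mu_1$, and for $(r,\rho)=(2,1)$ if $\mu_3<1<\mu_2$. Since $K^{\alg}$ embeds in $k$ over $K$, it suffices to find a point algebraic over $K$ whose orbit is dense and lies in $V_0$. Assume that there is none.

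Let $h$ be any iterate of $f$, and let $U$ be any $h$-disc whose $f$-orbits lie in $V_0$. Take the points given by Theorem \ref{total}, and discard those lying on the finitely many hypersurfaces of Lemma \ref{hyper}. The remaining points are still dense in $U$. For each of them, the closure of the $h$-orbit is a totally invariant subvariety. It is not a point, since $\deg h>1$. It is not a hypersurface, and by assumption it is not $X$. Such a disc exists by Lemma \ref{disc}. Hence $d=3$, and in every such disc the points whose orbit closure is a totally invariant curve are dense.

In particular there are an iterate $g=f^N$ and a curve $C$, totally invariant under $g$, which contains a point whose $f$-orbit lies in $V_0$. Enlarge $K$ so that $C$ is defined over it. Apply Section \ref{curves} to $g$, $C$ and the open set
$$V=\{x: f^i(x)\in V_0\text{ for }0\le i<N\}.$$
By Lemma \ref{model}(3), the $f$-orbits of the points of $U_\e$ lie in $V_0$. So the previous paragraph proves $(*)$.

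We now determine the dynamical degrees. By \eqref{bez} we have $\mu_1\mu_2\mu_3=\lambda_3\le\lambda_1=\mu_1$, so $\mu_2\mu_3\le1$. If $\mu_2>1$, then $\mu_3<1<\mu_2$, and the pointwise fixed curve of Theorem \ref{stab}(1) contradicts Lemma \ref{gap} with $\rho=1$. So $\mu_2\le1<\lambda_3$. If $\lambda_3<\mu_1$, then $C$ contradicts Lemma \ref{gap} with $\rho=\lambda_3$. Hence $\lambda_3=\mu_1$, that is, $\mu_2\mu_3=1$. Since $\mu_3\le\mu_2\le1$, we get $\mu_2=\mu_3=1$ and
$$\lambda_1=\lambda_2=\lambda_3=\deg f>1 .$$

Dang and Favre \cite[Theorem 1]{DF} proved that a dominant rational self-map of a normal projective variety in characteristic zero with $\lambda_1^2>\lambda_2$ satisfies $\deg_1(f^n)=O(\lambda_1^n)$. This applies to $f$, and gives $\deg_1(h^k)=O(\delta^k)$ for the iterate $h$ of Section \ref{curves}. By Theorem \ref{stab}(2), $f$ has a non-constant invariant rational function. This contradiction completes the proof.
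\end{proof}

\begin{thebibliography}{BGT}

\bibitem[Am]{Am} E. Amerik, Existence of non-preperiodic algebraic points for a rational self-map of infinite order, Math. Res. Lett. 18 (2011).

\bibitem[ABR]{ABR} E. Amerik, F. Bogomolov, M. Rovinsky, Remarks on endomorphisms and rational points, Compos. Math. 147 (2011).

\bibitem[AC]{AC} E. Amerik, F. Campana, Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial, Pure Appl. Math. Q. 4 (2008).

\bibitem[BGT]{BGT} J. Bell, D. Ghioca, T. Tucker, The dynamical Mordell--Lang problem for \'etale maps, Amer. J. Math. 132 (2010).

\bibitem[BMT]{BMT} J. Bell, R. Moosa, A. Topaz, Invariant hypersurfaces, J. Inst. Math. Jussieu 21 (2022).

\bibitem[BS1]{BS1} A. Borisov, M. Sapir, Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms, Invent. Math. 160 (2005).

\bibitem[BS2]{BS2} A. Borisov, M. Sapir, Polynomial maps over $p$-adics and residual properties of mapping tori of group endomorphisms, Int. Math. Res. Not. (2009).

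\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, Formal and rigid geometry IV. The reduced fibre theorem, Invent. Math. 119 (1995).

\bibitem[Da]{Da} N.-B. Dang, Degrees of iterates of rational maps on normal projective varieties, Proc. Lond. Math. Soc. 121 (2020).

\bibitem[DF]{DF} N.-B. Dang, C. Favre, Spectral interpretations of dynamical degrees and applications, Ann. of Math. 194 (2021).

\bibitem[Hr]{Hr} E. Hrushovski, The elementary theory of the Frobenius automorphisms, arXiv:math/0406514.

\bibitem[Ka]{Ka} B. Kahn, Sur le groupe des classes d'un sch\'ema arithm\'etique, Bull. Soc. Math. France 134 (2006).

\bibitem[La]{La} S. Lang, Fundamentals of Diophantine Geometry, Springer, 1983.

\bibitem[Liu]{Liu} Q. Liu, Algebraic Geometry and Arithmetic Curves, Oxford University Press, 2002.

\bibitem[MW]{MW} Y. Matsuzawa, L. Wang, Arithmetic degrees and Zariski dense orbits of cohomologically hyperbolic maps, Trans. Amer. Math. Soc. (2024).

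\bibitem[MX]{MX} Y. Matsuzawa, J. Xie, Arithmetic degree and its application to Zariski dense orbit conjecture, arXiv:2409.06160.

\bibitem[MS]{MS} A. Medvedev, T. Scanlon, Invariant varieties for polynomial dynamical systems, Ann. of Math. 179 (2014).

\bibitem[Po]{Po} B. Poonen, $p$-adic interpolation of iterates, Bull. Lond. Math. Soc. 46 (2014).

\bibitem[Va]{Va} Y. Varshavsky, Intersection of a correspondence with a graph of Frobenius, J. Algebraic Geom. 27 (2018).

\bibitem[X0]{X0} J. Xie, The existence of Zariski dense orbits for polynomial endomorphisms of the affine plane, arXiv:1510.07684.

\bibitem[X1]{X1} J. Xie, The existence of Zariski dense orbits for endomorphisms of projective surfaces (with an appendix in collaboration with T. Tucker), arXiv:1905.07021.

\bibitem[X2]{X2} J. Xie, Algebraic dynamics and recursive inequalities, arXiv:2402.12678.

\bibitem[Zh]{Zh} S.-W. Zhang, Distributions in algebraic dynamics, Surveys in Differential Geometry X, International Press, 2006.

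\end{thebibliography}

\end{document}
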